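\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\epsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bj}{\mathbf j}
\newcommand{\bp}{\mathbf p}
\newcommand{\ba}{\mathbf a}
\newcommand{\rmd}{{\rm d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sequential dynamical systems on a lattice]{Gaussian bounds and the invariance principle for sequential dynamical systems on a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

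\begin{abstract}
We study sequential dynamical systems on $\Z^d\times M$ in which the map applied to a particle depends on the time and on the cell that the particle occupies. The transfer operators have no spectral gap. We assume that the maps preserve the measure, satisfy a uniform Lasota--Yorke inequality, mix locally and carry no macroscopic current. For every such system we prove two-sided Gaussian bounds and polynomial loss of memory. For every stationary ergodic medium, in every dimension, we prove the quenched invariance principle and local limit theorem. If the medium is independent in space, with arbitrary dependence on time, we obtain polynomial rates, both almost surely and in the Wasserstein distance. The results apply to deterministic walks in random environment driven by non-Markov expanding maps, with no smallness assumption on the disorder.
\end{abstract}

\maketitle

\section{Introduction}

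A sequential dynamical system \cite{BB84} is a composition $T_n\circ\cdots\circ T_1$ of maps that change with time. For expanding maps of a compact space, the statistical theory of such compositions is well developed. Conze and Raugi \cite{CR07} proved the central limit theorem (CLT), Haydn et al.\ \cite{HNTV17} the almost sure invariance principle, and Dolgopyat and Hafouta \cite{DH25} the Berry--Esseen theorem. Liu and Wang \cite{LW24} obtained the Wasserstein rate $O(\Sigma_n^{-1/2+\delta})$ in the invariance principle, where $\Sigma_n^2$ is the variance. They left open the case of transfer operators that are not quasi-compact. Fleming-V\'azquez and Wang \cite{FW26} have since treated slowly mixing sequences on a probability space.

In these works the sequence of maps is prescribed in advance. This is not so in one of the main problems behind the subject, transport in an inhomogeneous medium. There each cell of a lattice carries its own map. The orbit selects the sequence that acts on it, and it keeps returning to cells that it has already seen. Such systems are called deterministic walks in random environment \cite{Le06,AL20}, and their prototype is the random Lorentz gas. Demers and Liverani \cite{DL25} prove the CLT for prescribed sequences of billiards, and identify the control of the lattice displacement as the part of the problem that is still missing.

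Little is known about this displacement, even for expanding maps. Aimino and Liverani \cite{AL20} reduced a class of these systems to random walks with long memory. They proved laws of large numbers and, in dimension one, recurrence. Dolgopyat and Karagulyan \cite{DK23} proved the CLT on $\Z$ in the presence of a drift, and Lepp\"anen \cite{Lep25} treated a one-dimensional model with intermittent dynamics. For the Lorentz gas, Dolgopyat, Sz\'asz and Varj\'u \cite{DSV09} allowed periodicity to fail in a bounded region. Maps with a Markov structure reduce to random walks, for which much more is available; see \cite{To86,De99,DK08,KT17}. To our knowledge, the literature contains no invariance principle for non-Markov maps in a disordered medium of dimension $d\ge2$.

In this paper we control the displacement for conservative systems, in the Banach space setting of \cite{CR07,HNTV17,LW24}. There are three results.
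\begin{itemize}
\item For every medium satisfying our assumptions, with arbitrary dependence on space and time, densities obey Gaussian upper and lower bounds and a H\"older estimate (Theorem~\ref{thA}). Orbits are recurrent exactly when $d\le2$.
\item For every stationary ergodic medium, the quenched invariance principle and local limit theorem hold (Theorem~\ref{thB}).
\item For media that are independent in space, the invariance principle holds with a polynomial rate. No stationarity or mixing in time is needed (Theorem~\ref{thC}).
\end{itemize}
We measure convergence in the Wasserstein distance $\cW_p$ on $C([0,1],\R^d)$ with the supremum norm. Thus $\cW_p(Y,Y')$ is the infimum of $\|\sup_t|Y(t)-Y'(t)|\|_p$ over all couplings of the two processes.

The main new ingredient is Lemma~\ref{poinc}. A deterministic map has no ellipticity, but a non-invertible map dissipates the $L^2$ norm of densities. We show that along an evolution this dissipation controls the local oscillation in the \emph{strong} norm. It follows that every diffusive scaling limit solves a uniformly parabolic equation, to which the theorems of Nash \cite{Na58} and Moser \cite{Mo64} apply. We then transfer their estimates back to the dynamics.

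Several tools are borrowed from analysis. The passage to the limit follows the div-curl argument of Murat and Tartar \cite{MT97}, and the transfer of regularity is the compactness method of Avellaneda and Lin \cite{AvL87}. We use Davies' exponential weights \cite{Da87}, the chaining and oscillation arguments of Fabes and Stroock \cite{FS86}, and Widman's hole filling \cite{Wi71}. Estimating the influence of one cell in order to get a rate goes back to Yurinskii \cite{Yu86}. For parabolic equations, Gaussian bounds are due to Aronson \cite{Ar67}, and to Osada \cite{Os87} in the presence of a bounded stream function. Rates for coefficients with finite range of dependence in space and time are in \cite{ABM18}.

Section 2 contains the assumptions and the main results. Section 3 develops the energy estimates. We prove the Gaussian bounds in Section 4 and the invariance principles in Section 5. Section 6 gives two classes of examples, and the appendix states three theorems that we quote.

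We write $|z|$ for the supremum norm, $B_r(z)=\{y\in\Z^d:|y-z|\le r\}$, and $\|\cdot\|_p$ for the $L^p$-norm. Unless a subscript indicates more, the constants $C,c>0$ depend only on $d$ and the constants in the assumptions. Their values may vary. We write $\mathfrak g_\Gamma$ for the centered Gaussian density with covariance $\Gamma$, and $\mathbf B$ for a standard Brownian motion in $\R^d$.

\section{Setting and main results}

\subsection{Sequential dynamical systems on a lattice}
Let $M$ be a compact metric space with a Borel probability measure $m$, and let $d\ge1$. The phase space is $X=\Z^d\times M$, with the product $\mu$ of counting measure and $m$. We call $M_z=\{z\}\times M$ a cell and write $\pi:X\to\Z^d$ for the projection. Functions and subsets of $\Z^d$ are lifted to $X$ by $\pi$.

Let $\cV\subset L^\infty(m)$ be a Banach space, dense in $L^1(m)$, whose unit ball is closed in $L^1(m)$ and whose norm satisfies
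\[
\|1\|_\cV=1,\qquad \|v\|_\infty\le\|v\|_\cV,\qquad \||v|\|_\cV\le\|v\|_\cV .
\]
The spaces of functions of bounded variation, H\"older functions and quasi-H\"older functions are examples. For a function $f$ on $X$, put
\[
\|f\|_{[z]}=\|f(z,\cdot)\|_\cV,\qquad \|f\|=\sum_z\|f\|_{[z]},\qquad \bar f(z)=\int_{M_z}f\,\rmd\mu .
\]
A \emph{density} will mean a function $f\ge0$, supported in finitely many cells, with $\int f\,\rmd\mu=1$ and $\|f\|<\infty$. We write $\chi_{z,r}$ for the uniform density on $B_r(z)$, so that $\|\chi_{z,r}\|=1$.

Let $T_n:X\to X$, $n\ge1$, be measurable maps with transfer operators $P_n$ relative to $\mu$. Set
\[
\cT_{s,t}=T_t\circ\cdots\circ T_{s+1},\qquad \cP_{s,t}=P_t\cdots P_{s+1},\qquad Z_n=\pi\circ\cT_{0,n}.
\]
We regard $Z_n$ as a random variable on $(X,f\mu)$ for a density $f$. Let $W_n$ be the piecewise linear process on $[0,1]$ with $W_n(k/n)=Z_k/\sqrt n$.

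\subsection{Assumptions}
Fix $A\ge1$ and $\gamma\in(0,1)$.

{\bf Property (INV).} Each $T_n$ preserves $\mu$, and $|\pi\circ T_n-\pi|\le1$.

{\bf Property (DFLY).} For all $s,n\ge0$ and all $f$ with $\|f\|<\infty$,
\[
\|\cP_{s,s+n}f\|\le A\gamma^n\|f\|+A\|f\|_1 .
\]

{\bf Property (MIX).} For each $a\ge1$ there are $n(a)\ge1$ and $\kappa(a)>0$ with the following property. If $f,g$ are densities supported in $M_z,M_y$ respectively, where $|y-z|\le1$ and $\|f\|,\|g\|\le a$, then for every $s$,
\[
\int\min\big(\cP_{s,s+n(a)}f,\ \cP_{s,s+n(a)}g\big)\,\rmd\mu\ge\kappa(a).
\]

Let $E_n(z,y)=M_z\cap T_n^{-1}M_y$. The net flow from $z$ to $y$ is $b_n(z,y)=\mu(E_n(z,y))-\mu(E_n(y,z))$.

{\bf Property (FLUX).} There are alternating functions $h_n:(\Z^d)^3\to[-A,A]$, vanishing unless their three arguments are within distance $1$ of each other, such that $b_n(z,y)=\sum_xh_n(z,y,x)$.

Thus the net flow is a sum of bounded circulations around triangles, which is the discrete form of a bounded stream function. In particular, (FLUX) holds if adjacent cells exchange equal amounts of measure. We call a sequence $\{T_n\}$ \emph{admissible} if it has these four properties.

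\subsection{Main results}
The first theorem involves no randomness.

\begin{thm}\label{thA}
Let $\{T_n\}$ be admissible. There is $\alpha\in(0,1)$, depending only on $d$ and the constants in the assumptions, such that the following hold for all $s\ge0$, $n\ge1$ and $z,y,y'\in\Z^d$. Here $f$ is supported in $M_z$ and $u=\cP_{s,s+n}f$.
\begin{enumerate}
\item[(a)] $\|u\|_{[y]}\le C\|f\|\,n^{-d/2}e^{-c|y-z|^2/n}$.
\item[(b)] $\|u-\bar u(y')\|_{[y]}\le C\|f\|\,n^{-d/2}\big((1+|y-y'|)/\sqrt n\big)^\alpha$.
\item[(c)] If $f$ is a density with $\|f\|\le a$, $n\ge C_a$ and $|y-z|\le c_an$, then
\[
u\ge c_an^{-d/2}e^{-C|y-z|^2/n}\quad\text{a.e.\ on }M_y.
\]
\item[(d)] If $g$ is supported in $B_r(z)$, $r\ge1$, and $\int g\,\rmd\mu=0$, then
\[
\|\cP_{s,s+n}g\|_1\le C(r/\sqrt n)^\alpha\|g\|.
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{polya}
Let $\{T_n\}$ be admissible. If $d\le2$ and $\mu(E)>0$, then almost every orbit visits $E$ infinitely often. If $d\ge3$, then $|Z_n|\to\infty$ almost everywhere.
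\end{cor}

Now let the maps $T_n^\omega$ depend jointly measurably on a point $\omega$ of a probability space $(\Omega,\P)$. We assume that each sequence $\{T_n^\omega\}$ is admissible, with constants independent of $\omega$. We consider two situations.

{\bf Property (ERG).} The maps are defined for all $n\in\Z$. There is an ergodic measure-preserving action $\{\sigma_{t,z}\}$ of $\Z\times\Z^d$ on $\Omega$ such that replacing $\omega$ by $\sigma_{t,z}\omega$ translates the maps $T_n^\omega$, and the measurably chosen functions $h_n^\omega$, by $(t,z)$.

{\bf Property (IND).} The family $\omega=(\omega_z)_{z\in\Z^d}$ is i.i.d. Translating $\omega$ translates the maps in space. For some $L\ge1$, the restriction of $T_n^\omega$ to $M_z$ depends only on $n$ and $(\omega_y)_{y\in B_L(z)}$.

Both properties allow the maps to be independent of $n$. Property (IND) puts no restriction on the dependence on $n$.

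\begin{thm}\label{thB}
Assume (ERG). There is a deterministic positive definite matrix $\Gamma$ such that for almost every $\omega$, every density $f$ and every $p\ge1$,
\[
n^{d/2}\sup_y\|\cP_{0,n}f-\mathfrak g_{n\Gamma}(y)\|_{[y]}\to0\qquad\text{and}\qquad\cW_p(W_n,\Gamma^{1/2}\mathbf B)\to0 .
\]
\end{thm}

\begin{thm}\label{thC}
Assume (IND). There are $\delta>0$, deterministic symmetric matrices $cI\le\Gamma_k\le CI$, and a random variable $\mathcal K(\omega)$ with moments of all orders, such that the following holds. For almost every $\omega$ and every density $f$ supported in $M_0$, an extension of $(X,f\mu)$ carries independent centered Gaussian vectors $Y_k$, with covariances $\Gamma_k$, such that
\begin{equation}\label{asip}
\Big\|\max_{k\le n}\Big|Z_k-\sum_{i=1}^kY_i\Big|\Big\|_p\le C_{p,f}\,\mathcal K(\omega)\,n^{1/2-\delta}\qquad\text{for all }n,p\ge1 .
\end{equation}
Consequently $Z_n-\sum_{i\le n}Y_i=o(n^{1/2-\delta/2})$ almost surely, and
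\[
\cW_p(W_n,\mathbf B_n)\le C_{p,f}\,\mathcal K(\omega)\,n^{-\delta},\qquad\text{where }\mathbf B_n(t)=\frac1{\sqrt n}\int_0^{nt}\Gamma_{\lceil s\rceil}^{1/2}\,\rmd\mathbf B(s).
\]
If some $\P$-preserving map $\sigma$ satisfies $T_n^{\sigma\omega}=T_{n+1}^\omega$, then $\Gamma_k$ can be taken independent of $k$.
\end{thm}

\begin{rem}
Part (d) of Theorem~\ref{thA} replaces the exponential loss of memory assumed in \cite{CR07,HNTV17,LW24}. It implies (MIX), so that assumption is necessary. Invariance of $\mu$ cannot simply be dropped, since piecewise linear Markov maps can reproduce Sinai's walk \cite{Si82}, which moves on the scale $(\log n)^2$. Without (FLUX) there may be a drift.
\end{rem}

\begin{rem}
The exponents $\alpha$ and $\delta$ are not explicit, and we do not claim that they are optimal. We also do not treat the Lorentz gas itself, since the spaces used for billiards are not contained in $L^\infty$.
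\end{rem}

\section{Energy estimates}

In Sections 3 and 4, $\{T_n\}$ is admissible. By (INV), $P_n$ acts on locally integrable functions, $P_n1=1$, and $(P_nv)\circ T_n$ is the conditional expectation of $v$ given $T_n$. A \emph{solution} starting at time $s$ is a sequence $u_t=\cP_{s,t}u_s$, $t\ge s$, with $\|u_s\|_{[z]}<\infty$ for every $z$. No sign or decay is required. Define the local oscillation and the local dissipation by
\begin{align*}
G(v,z)&=\max_{|y-z|\le1}\|v-\bar v(z)\|_{[y]},\\
D_t(v,z)&=\int_{T_{t+1}^{-1}M_z}\big(v-(P_{t+1}v)\circ T_{t+1}\big)^2\rmd\mu .
\end{align*}
Both $G$ and $D_t^{1/2}$ are seminorms in $v$, and for every constant $k$,
\begin{equation}\label{triv}
D_t(v,z)^{1/2}\le G(v,z)\le2\max_{|y-z|\le1}\|v-k\|_{[y]} .
\end{equation}
For a solution we write $G_t(z)=G(u_t,z)$ and $D_t(z)=D_t(u_t,z)$. The next lemma is a converse to the first inequality in \eqref{triv}, valid for solutions.

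\begin{lem}\label{poinc}
There are integers $K>N\ge1$ such that every solution satisfies, for $t\ge s+N$ and $B=B_{N+1}(z)$,
\[
G_t(z)^2\le\frac1{8|B|}\sum_{y\in B}G_{t-N}(y)^2+C\sum_{t'=t-N}^{t+K}\ \sum_{y\in B_K(z)}D_{t'}(y).
\]
\end{lem}

\begin{proof}
1. Let $H_t(y)=\max_{|y'-y|\le1}\int_{M_{y'}}|u_t-\bar u_t(y)|\,\rmd\mu$. Given $\eps\in(0,1)$, put $a=16/\eps$ and $n=n(a)$. We claim that
\begin{equation}\label{weak}
H_t(y)\le\eps G_t(y)+C_\eps\sum_{k=0}^{n-1}\ \sum_{x\in B_{n+1}(y)}D_{t+k}(x)^{1/2}.
\end{equation}
We may assume that $H:=H_t(y)>\eps G_t(y)$. Choose the sign in $v=\pm(u_t-\bar u_t(y))$, and choose $y'$, so that $\int_{M_{y'}}v_+\ge H/2$. The functions
\[
(v-H/4)_+1_{M_{y'}}\qquad\text{and}\qquad(H/8-v)_+1_{M_y}
\]
have integrals at least $H/8$ and norms at most $2G_t(y)$. Normalize them to densities $f$ and $g$. Then $\|f\|,\|g\|\le a$. With $\cP=\cP_{t,t+n}$ and $v'=\cP v$, property (MIX) gives
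\begin{align*}
\int(f+g)\,|v-v'\circ\cT_{t,t+n}|\,\rmd\mu&\ge\int\cP f\,(H/4-v')_+\,\rmd\mu+\int\cP g\,(v'-H/8)_+\,\rmd\mu\\
&\ge\kappa(a)H/8 .
\end{align*}
On the left, use $f+g\le2a1_{B_1(y)}$ and telescope along the orbit. Invariance of $\mu$ and the Cauchy--Schwarz inequality then give \eqref{weak}.

2. Let $v=(u_{t-N}-\bar u_{t-N}(z))1_B$. Then $u_t-\bar u_{t-N}(z)=\cP_{t-N,t}v$ on $B_1(z)$. Moreover,
\[
\|v\|\le\sum_{y\in B}G_{t-N}(y)+\|v\|_1,\qquad\|v\|_1\le2|B|\sum_{y\in B}H_{t-N}(y),
\]
the second bound by joining each cell of $B$ to $z$ with a path. Hence \eqref{triv} and (DFLY) yield
\[
G_t(z)\le2A\gamma^N\sum_{y\in B}G_{t-N}(y)+8A|B|\sum_{y\in B}H_{t-N}(y).
\]
Since $|B|$ is polynomial in $N$, we can choose $N$ and then $\eps$ so that $2A\gamma^N+8A|B|\eps\le1/(4|B|)$. Insert \eqref{weak} and square.
\end{proof}

For a weight $\eta(t,z)\ge0$, $t\ge s$, let $\eta^*(t,z)$ be the maximum of $|\eta(t',y)-\eta(t,z)|$ over $t'\ge s$, $|t'-t|\le K$ and $|y-z|\le K$. Suppose that $\sum_z\eta^2G_t^2<\infty$ for each $t$. Then
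\begin{equation}\label{wp}
\sum_{t,z}\eta^2G^2\le C\sum_{t,z}\big(\eta^2D+(\eta^*)^2G^2\big)+C\sum_{t<s+N}\sum_z\eta^2G^2 .
\end{equation}
To see this, multiply Lemma~\ref{poinc} by $\eta(t,z)^2\le2\eta(t',y)^2+2\eta^*(t',y)^2$ and sum over $z$ and $s+N\le t\le t_1$. Absorb the first term on the right, use $D\le G^2$, and let $t_1\to\infty$. The last term of \eqref{wp} is controlled by the initial data, because (DFLY) gives
\begin{equation}\label{init}
G_t(z)\le C\sum_{y\in B_{N+1}(z)}\|u_s\|_{[y]}\qquad\text{for }s\le t<s+N.
\end{equation}

Next we record two conservation laws. Let $e_t(z)=\int_{M_z}u_t^2\,\rmd\mu$, let $\langle u\rangle_{zyx}=(\bar u(z)+\bar u(y)+\bar u(x))/3$, and for $i=1,2$ put
\[
J^{(i)}_t(z,y)=\int_{E_{t+1}(z,y)}u_t^i\,\rmd\mu-\int_{E_{t+1}(y,z)}u_t^i\,\rmd\mu-\sum_xh_{t+1}(z,y,x)\,\langle u_t\rangle_{zyx}^i ,
\]
where $i$ is an exponent. These functions are antisymmetric in $(z,y)$ and vanish if $|y-z|>1$. The last term has zero sum over $y$, since $h_{t+1}$ is alternating. Therefore
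\[
\bar u_{t+1}(z)-\bar u_t(z)=-\sum_yJ^{(1)}_t(z,y),\qquad e_{t+1}(z)-e_t(z)+D_t(z)=-\sum_yJ^{(2)}_t(z,y).
\]
Write $J=J^{(1)}$. By (FLUX), $J$ and $J^{(2)}$ vanish on constants. Expanding around $\bar u_t(z)$ gives
\[
|J_t(z,y)|\le CG_t(z),\qquad J^{(2)}_t(z,y)=2\bar u_t(z)J_t(z,y)+O(G_t(z)^2).
\]
So if $\phi:\Z^d\to\R$ or $u_t$ is supported in finitely many cells, summation by parts yields
\begin{align}
\sum_z\phi\,(\bar u_{t+1}-\bar u_t)&=\frac12\sum_{|y-z|\le1}(\phi(y)-\phi(z))J_t(z,y),\label{mass}\\
\sum_z\phi\,(e_{t+1}-e_t+D_t)&=\sum_{|y-z|\le1}(\phi(y)-\phi(z))\big(\bar u_t(z)J_t(z,y)+O(G_t(z)^2)\big).\label{energy}
\end{align}
We call $j_t(z)=\frac12\sum_y(y-z)J_t(z,y)$ the current, and write $\nabla\bar u_t$ for the discrete gradient. Both are $O(G_t(z))$.

Let $Q_R=Q_R(t_0,z_0)=\{t:|t-t_0|\le R^2\}\times B_R(z_0)$. We only use cylinders with $t_0-R^2\ge s$.

\begin{prop}\label{cacc}
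For $R\ge C$, every solution satisfies
\[
\sum_{Q_{R/2}}G_t(z)^2\le CR^{-2}\sum_{Q_R}\|u_t\|_{[z]}^2 .
\]
\end{prop}

\begin{proof}
Let $\eta(t,z)=\zeta((t-t_0)/R^2,(z-z_0)/R)$, where $\zeta\ge0$ is a fixed smooth function with compact support in $(-1,1)^{1+d}$ and $\eta=1$ on $Q_{R/2}$. Let $S=R^{-2}\sum_{Q_R}\|u_t\|_{[z]}^2$. Apply \eqref{energy} with $\phi=\eta(t,\cdot)^2$ and sum over $t$. Using \eqref{triv}, we get
\[
\sum\eta^2D\le CS+C\Big(S\sum\eta^2G^2\Big)^{1/2}.
\]
Since $\eta^*\le C/R$, \eqref{wp} gives $\sum\eta^2G^2\le C\sum\eta^2D+CS$. Combine the two inequalities.
\end{proof}

\begin{prop}\label{gaff}
There is $\lambda_0>0$ such that, if $0<\lambda\le\lambda_0$ and $u_s$ is supported in finitely many cells, then
\[
\sum_ze^{2\lambda|z|}\|u_t\|_{[z]}^2\le Ce^{C\lambda^2(t-s)}\sum_ze^{2\lambda|z|}\|u_s\|_{[z]}^2 .
\]
\end{prop}

\begin{proof}
Let $I$ be the sum on the right. Take
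\[
\eta^2=\exp\big(2\lambda\min(|z|,\rho)-\Lambda\lambda^2(t-s)\big),\qquad\Lambda\ge1,\quad\Lambda\lambda\le1 .
\]
Then $\eta^*\le C\lambda\eta$. Put $\mathcal E_t=\sum_z\eta^2e_t$, $\mathcal S=\sum_t\mathcal E_t$ and $\mathcal G=\sum\eta^2G^2$. These are finite because $\|u_t\|\le2A\|u_s\|$. By \eqref{energy},
\begin{equation}\label{step}
e^{\Lambda\lambda^2}\mathcal E_{t+1}-\mathcal E_t+\sum_z\eta^2D_t\le C\lambda\sum_z\eta^2(e_t^{1/2}+G_t)G_t .
\end{equation}
Sum over $t$ and use \eqref{wp} and \eqref{init}. With constants independent of $\Lambda$, we obtain
\[
\Lambda\lambda^2\mathcal S+c\,\mathcal G\le CI+C\lambda(\mathcal S\mathcal G)^{1/2}+C\lambda\mathcal G .
\]
Choosing $\Lambda$ large and then $\lambda_0$ small gives $\lambda^2\mathcal S+\mathcal G\le CI$. Partial sums of \eqref{step} now give $\mathcal E_t\le CI$. Finally, use $\|u_t\|_{[z]}^2\le2e_t(z)+2G_t(z)^2$ and let $\rho\to\infty$.
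\end{proof}

The last two estimates of this section are needed only for Theorem~\ref{thC}.

\begin{prop}\label{source}
Suppose that $w_s=0$ and $w_t=P_tw_{t-1}+\sum_xg_{t,x}$ for $t>s$. Assume that $g_{t,x}$ is supported in $B_L(x)$, has integral zero, and vanishes for all but finitely many $(t,x)$. Then
\[
\sup_t\|w_t\|_2^2\le C_L\,I,\qquad I=\sum_{t,x}\|g_{t,x}\|^2 .
\]
\end{prop}

\begin{proof}
Put $\mathcal G=\sum_{t,z}G(w_t,z)^2$ and $\mathcal D=\sum_{t,z}D_t(w_t,z)$. We have $\mathcal D<\infty$, since $w$ is eventually a solution in $L^2$. Apply Lemma~\ref{poinc} at $(t,z)$ to the solution that starts from $w_{t-N}$ at time $t-N$. Near $(t,z)$, it differs from $w$ in the cell norms by at most a constant times the sum of the nearby $\|g_{t',x}\|$. So the lemma holds for $w$, with $1/4$ in place of $1/8$ and with the squares of these norms added. Summing as in \eqref{wp} gives $\mathcal G\le C\mathcal D+C_LI$.

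Since $g_{t+1,x}$ has integral zero,
\[
\Big|\int g_{t+1,x}\,P_{t+1}w_t\,\rmd\mu\Big|\le C_L\|g_{t+1,x}\|\sum_{y\in B_{L+1}(x)}G(w_t,y).
\]
Also $\|P_{t+1}w_t\|_2^2=\|w_t\|_2^2-\sum_zD_t(w_t,z)$. Expanding $\|w_{t+1}\|_2^2$ and summing over $t$, we find
\[
\sup_t\|w_t\|_2^2+\mathcal D\le C_LI+C_L(I\mathcal G)^{1/2}.
\]
The result follows.
\end{proof}

\begin{prop}\label{hole}
There is $\theta\in(0,1)$ such that the solution with $u_s=\chi_{z,r}$, $r\ge1$, satisfies $\sum_{t\ge s}G_t(x)^2\le Cr^{-d-\theta}$ for every $x$.
\end{prop}

\begin{proof}
Let $F(\rho)=\sum_{t\ge s}\sum_{y\in B_\rho(x)}G_t(y)^2$. Since $\sum D\le\|u_s\|_2^2$, \eqref{wp} with $\eta=1$ gives $F(\infty)\le Cr^{-d}$.

For $\rho>K$, let $\eta:\Z^d\to[0,1]$ be $(1/\rho)$-Lipschitz, equal to $1$ on $B_{2\rho}(x)$ and to $0$ outside $B_{3\rho}(x)$. Then $\eta^*$ vanishes outside $\mathcal R=B_{4\rho}(x)\setminus B_\rho(x)$. Let $k_t$ be the mean of $\bar u_t$ with weight $\eta^2$. It minimizes $\int\eta^2(u_t-k)^2\rmd\mu$ over constants $k$. Hence, if we apply \eqref{energy} at time $t$ to $u-k_t$ and sum over $t$, the energies telescope to give
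\[
\sum\eta^2D\le C\rho^dr^{-2d}+\frac C\rho\sum_t\sum_{\mathcal R}\big(|\bar u_t-k_t|+G_t\big)G_t .
\]
The discrete Poincar\'e inequality gives $\sum_{B_{4\rho}(x)}|\bar u_t-k_t|^2\le C\rho^2\sum_{B_{4\rho}(x)}G_t^2$. Together with \eqref{wp} and \eqref{init}, this yields
\begin{align*}
F(\rho)&\le C\rho^dr^{-2d}+CF(4\rho)^{1/2}\big(F(4\rho)-F(\rho)\big)^{1/2}\\
&\le C\rho^dr^{-2d}+\tfrac12F(4\rho)+C\big(F(4\rho)-F(\rho)\big).
\end{align*}
So $F(\rho)\le4^{-\theta}F(4\rho)+C\rho^dr^{-2d}$ for some $\theta\in(0,1)$. Iterate from $\rho=K+1$ until $\rho$ exceeds $r$.
\end{proof}

\section{Proof of Theorem \ref{thA}}

{\bf Step 1. Scaling limits solve parabolic equations.}
Given $R_k\to\infty$, the rescaling of a function $F^k$ on $\Z\times\Z^d$ is
\[
(\tau,x)\mapsto F^k(\lfloor R_k^2\tau\rfloor,\lfloor R_kx\rfloor).
\]
We allow the origin of space and time to be moved. Let $\mathcal O\subset\R\times\R^d$ be an open box, possibly unbounded.

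\begin{prop}\label{blow}
For each $k$, let $u^k$ be a solution for some admissible sequence, with admissibility constants independent of $k$. Suppose that, on each compact subset of $\mathcal O$, the rescalings of $\bar u^k$ and $R_kG^k$ are eventually defined and bounded in $L^2$. Then, along a subsequence, the rescalings satisfy
\[
\bar u^k\to U,\qquad R_k\nabla\bar u^k\rightharpoonup\nabla U,\qquad R_kj^k\rightharpoonup\bj\qquad\text{in }L^2_{\rm loc}(\mathcal O),
\]
where the first convergence is strong. The limits satisfy
\begin{equation}\label{const}
\partial_\tau U+\dv\bj=0,\qquad c\big(|\bj|^2+|\nabla U|^2\big)\le-\bj\cdot\nabla U\quad\text{a.e.}
\end{equation}
In particular, $\partial_\tau U=\dv(\ba\nabla U)$ for a measurable matrix field $\ba$ with $\ba\xi\cdot\xi\ge c|\xi|^2$ and $|\ba|\le C$.
\end{prop}

\begin{proof}
Write $R=R_k$. By \eqref{mass} and the Cauchy--Schwarz inequality, a fixed spatial mollification of the rescaled $\bar u^k$ changes by $O(|t-t'|^{1/2}/R)$ between times $t$ and $t'$. So these mollifications are precompact. By the gradient bound, they approximate the rescaled $\bar u^k$ in $L^2_{\rm loc}$, uniformly in $k$. This proves strong compactness. The weak limits exist because $|\nabla\bar u|+|j|\le CG$.

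Let $\varphi\in C_c^\infty(\mathcal O)$ and $\phi(t,z)=\varphi(t/R^2,z/R)$. Multiply \eqref{mass} by $R^{-d}$, sum over $t$ and pass to the limit. This gives $\partial_\tau U+\dv\bj=0$. Do the same in \eqref{energy}. Here $e_t=\bar u_t^2+O(G_t^2)$ and, locally, $\sum G^2=O(R^d)$. The product of $\bar u^k$ and $Rj^k$ converges weakly, since the first factor converges strongly. We obtain
\[
\lim R^{-d}\sum_{t,z}\phi D=\iint\big(U^2\partial_\tau\varphi+2U\bj\cdot\nabla\varphi\big)=-2\iint\varphi\,\bj\cdot\nabla U .
\]
The last equality comes from testing the equation with $\varphi U$. This is allowed because $U\in L^2H^1$ and $\partial_\tau U\in L^2H^{-1}$ locally.

Take $\varphi=\zeta^2$ with $0\le\zeta\in C_c^\infty(\mathcal O)$, and use \eqref{wp} with $\eta^2=\phi$. The term with $\eta^*$ is $O(R^{d-2})$. Weak lower semicontinuity gives
\[
\iint\zeta^2\big(|\bj|^2+|\nabla U|^2\big)\le-C\iint\zeta^2\,\bj\cdot\nabla U .
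\]
As $\zeta$ is arbitrary, \eqref{const} follows. Finally, where $\xi=\nabla U\ne0$, put
\[
\ba=\big(-(\bj\cdot\xi)I-\bj\otimes\xi+\xi\otimes\bj\big)/(\xi\cdot\xi),
\]
and put $\ba=I$ elsewhere. Then $\ba\nabla U=-\bj$, and the bounds on $\ba$ follow from \eqref{const}.
\end{proof}

{\bf Step 2. H\"older regularity.}

\begin{prop}\label{holder}
Let $R\ge1$, and let $\mathcal A^2$ be the average of $\|u_t\|_{[z]}^2$ over $Q_R(t_0,z_0)$. Then $\|u_{t_0}\|_{[z_0]}\le C\mathcal A$, and for $(t,y)\in Q_{R/2}(t_0,z_0)$,
\[
\|u_t-\bar u_{t_0}(z_0)\|_{[y]}\le C\Big(\frac{1+|y-z_0|+|t-t_0|^{1/2}}R\Big)^\alpha\mathcal A .
\]
\end{prop}

\begin{proof}
Let $\mathcal X(\rho)^2$ be the minimum, over constants $k$, of the average of $\|u_t-k\|_{[z]}^2$ on $Q_\rho$. Let $k_\rho$ be a minimizer. Let $\alpha=\alpha_0/2$, with $\alpha_0$ from Theorem~\ref{dgnm}. We claim that there are $\vartheta\in(0,1/4)$ and $R_0$ such that
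\begin{equation}\label{excess}
\mathcal X(\vartheta\rho)\le\vartheta^\alpha\mathcal X(\rho)\qquad\text{for }\rho\ge R_0 .
\end{equation}
Fix $\vartheta$, and suppose that \eqref{excess} fails for a sequence of systems, solutions and radii $R_k\to\infty$. We may normalize so that $\mathcal X(R_k)=1$ and the minimizer is $0$. By Proposition~\ref{cacc}, Proposition~\ref{blow} applies on $\mathcal O=(-\frac14,\frac14)\times(-\frac12,\frac12)^d$, and $\|U\|_{L^2(\mathcal O)}\le C$. Since $\|u_t-\bar u_t(z)\|_{[z]}\le G_t(z)$, Theorem~\ref{dgnm} gives
\[
\limsup\mathcal X(\vartheta R_k)\le C\vartheta^{2\alpha}
\]
along the subsequence. The constant does not depend on $\vartheta$, so this is a contradiction if $\vartheta$ is small.

Iterating \eqref{excess} gives $\mathcal X(\rho)\le C(\rho/R)^\alpha\mathcal A$ for $1\le\rho\le R$. The minimizers on two nested cylinders of comparable size differ by at most $C\mathcal X$, evaluated on the larger one. Summing a geometric series, we get
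\[
\|u_{t_0}-k_\rho\|_{[z_0]}\le C(\rho/R)^\alpha\mathcal A .
\]
Since $|k_R|\le2\mathcal A$, the first assertion follows. For the second, apply the same estimate at $(t,y)$, inside $Q_{R/2}(t,y)$. Then compare the two minimizers at a scale of order $1+|y-z_0|+|t-t_0|^{1/2}$.
\end{proof}

{\bf Step 3. The upper bound.}
We prove (a) and (b). Assume that $s=0$, $z=0$ and $\|f\|=1$. Let $u_t=\cP_{0,t}f$, so that $\|u_t\|\le2A$. For $\ell\ge2$ let
\[
\Theta=\sup_{t,y}\ \min(1+t,\ell)^{d/2}\|u_t\|_{[y]}<\infty .
\]
For $t\ge2$, use Proposition~\ref{holder} with $R^2=\min(t,\ell)/2$. In the average $\mathcal A^2$, bound one factor by $\Theta R^{-d}$ and the spatial sum of the other by $2A$. This gives $\|u_t\|_{[y]}^2\le C\Theta R^{-2d}$. Hence $\Theta^2\le C\Theta+C$, and $\Theta\le C$ uniformly in $\ell$. In particular,
\begin{equation}\label{diag}
\sum_y\|u_t\|_{[y]}^2\le C(1+t)^{-d/2}.
\end{equation}

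Put $t(\lambda)=\lfloor\lambda^{-2}\rfloor$ and
\[
\mathcal N(\lambda)=\lambda^{-d}\sum_ye^{2\lambda|y|}\|u_{t(\lambda)}\|_{[y]}^2 .
\]
For $\lambda\le\lambda_0$, apply Proposition~\ref{gaff} between the times $t(2\lambda)$ and $t(\lambda)$, and then the Cauchy--Schwarz inequality and \eqref{diag}. We get $\mathcal N(\lambda)\le C\mathcal N(2\lambda)^{1/2}$. Since $\mathcal N$ is bounded on $[\lambda_0,2\lambda_0]$, it is bounded on $(0,\lambda_0]$.

For $n\ge2\lambda^{-2}$, Proposition~\ref{gaff} from time $t(\lambda)$ and Proposition~\ref{holder} with $R=1/\lambda$ now give
\[
\|u_n\|_{[y]}\le C\lambda^de^{-\lambda|y|+C\lambda^2n}\le Cn^{-d/2}e^{-\lambda|y|+C'\lambda^2n}.
\]
Only $|y|\le n$ matters. Take $\lambda=\max(\sqrt{2/n},\eps|y|/n)$, where $\eps=\min(\lambda_0,1/(2C'))$. This proves (a) for large $n$, and (DFLY) covers bounded $n$. Part (b) follows from (a) and Proposition~\ref{holder} with $R^2=n/2$.

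\medskip
{\bf Step 4. The lower bound.}

\begin{lem}\label{unif}
Let $R_k\to\infty$ and $s_k/R_k^2\to\tau_0$. Let $f_k$ be densities with bounded norms, supported within distance $O(R_k)$ of the origin. Then Proposition~\ref{blow} applies to $u^k_t=R_k^d\cP_{s_k,t}f_k$ on $(\tau_0,\infty)\times\R^d$. Each limit $U$ is nonnegative and has integral $1$ at every time. Along the corresponding subsequence,
\[
\sup_y\|u^k_t-U(t/R_k^2,y/R_k)\|_{[y]}\to0,
\]
uniformly for $t/R_k^2$ in compact subsets of $(\tau_0,\infty)$.
\end{lem}

\begin{proof}
Apply (a) to the restriction of $f_k$ to each cell. This gives local boundedness and uniform Gaussian decay in space. Proposition~\ref{cacc} bounds $R_kG^k$ in $L^2_{\rm loc}$, and Proposition~\ref{holder} turns convergence in $L^2_{\rm loc}$ into locally uniform convergence in the cell norms. The Gaussian decay gives uniformity in $y$ and conservation of mass in the limit.
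\end{proof}

By Theorem~\ref{dgnm}, each such limit is strictly positive. Taking $R_k=\sqrt{n_k}$ and arguing by contradiction, we obtain the following. For each $a$ there are $c_a,C_a>0$ such that
\begin{equation}\label{near}
\cP_{s,s+n}f\ge c_a\,\chi_{z,2\sqrt n}
\end{equation}
whenever $n\ge C_a$ and $f$ is a density supported in $B_{\sqrt n}(z)$ with $\|f\|\le a$.

To prove (c), let $k=1+\lfloor8|y-z|^2/n\rfloor$ and $\ell=\lfloor n/k\rfloor$. Under the hypotheses of (c), with suitable constants, $\ell$ is as large as we wish. Split the time interval into $k$ pieces with lengths in $[\ell,2\ell]$. Choose $z=z_0,\dots,z_k=y$ with $|z_{i+1}-z_i|\le\sqrt\ell$. Apply \eqref{near} first to $f$ and then to each $\chi_{z_i,\sqrt\ell}$, $1\le i<k$. Positivity of the operators gives $u\ge c_ac^k\chi_{y,\sqrt\ell}$, which implies (c).

\medskip
{\bf Step 5. Loss of memory.}
We prove (d), with $z=0$. Let $a=4A+2$ and $\kappa=\min(c_a,1/2)$, where $c_a$ is from \eqref{near}. Fix $r_0$ with $r_0^2\ge C_a$ and $a\gamma^{r_0^2}\le1$. For integers $r\ge r_0$ with $2r^2\le n$, let
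\[
\Delta(r)=\sup\|\cP_{t,s+n}(f-f')\|_1 .
\]
The supremum is over $s\le t\le s+r^2$ and over densities $f,f'$ supported in $B_r(0)$ with norms at most $a$. Put $\Delta(r)=2$ if $2r^2>n$.

For such $t$ and $f$, let $F=\cP_{t,t+r^2}f$ and $\chi=\chi_{0,2r}$. Then $\|F\|\le2A$ and $F\ge\kappa\chi$. Given an integer $\ell\ge3$, let $F_k$ be the restriction of $F$ to $B_{\ell^{k+1}r}(0)\setminus B_{\ell^kr}(0)$, for $k\ge1$. By (a), $\|F_k\|\le C\exp(-c\ell^{2k})$. Define $\hat f$ by
\[
F=\kappa\chi+(1-\kappa)\hat f+\sum_{k\ge1}\Big(F_k-\chi\int F_k\,\rmd\mu\Big).
\]
Then $\hat f$ is a density supported in $B_{\ell r}(0)$, and $\|\hat f\|\le(2A+1)/(1-\kappa)\le a$. The $k$-th summand is $\|F_k\|(f_k-\chi)$, for a density $f_k$ supported in $B_{\ell^{k+1}r}(0)$ with $\|f_k\|\le2$. Subtracting the same decomposition for $f'$ gives
\[
\Delta(r)\le(1-\kappa)\Delta(\ell r)+C\sum_{k\ge1}e^{-c\ell^{2k}}\Delta(\ell^{k+1}r).
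\]
Choose $\ell$ so that $C\sum_ke^{-c\ell^{2k}}\ell^{k+1}\le\kappa/4$. Then decrease $\alpha$ so that $(1-\kappa)\ell^\alpha\le1-\kappa/2$. The finite number $S=\sup_rr^{-\alpha}\Delta(r)$ satisfies
\[
S\le\max\big(Cn^{-\alpha/2},(1-\kappa/4)S\big).
\]
Hence $\Delta(r)\le C(r/\sqrt n)^\alpha$. Finally, let $g$ be as in (d). Adding the same multiple of $\chi_{0,r}$ to $g_+$ and $g_-$, we can write $g=\|g\|(f-f')$ with densities of norm at most $2$. This proves (d) and completes the proof of Theorem~\ref{thA}. \qed

\begin{proof}[Proof of Corollary~\ref{polya}]
For $d\ge3$, use (a) and the Borel--Cantelli lemma. Let $d\le2$. We may assume that $E\subset M_y$. Start from the density $1_{M_0}$, and let $A_n=\cT_{0,n}^{-1}E$. By (c), $A_n$ has probability at least $c\mu(E)n^{-d/2}$ for large $n$. By (a), used twice, $A_n\cap A_{n+k}$ has probability at most $C(nk)^{-d/2}$. The Kochen--Stone lemma shows that $S=\limsup A_n$ has positive measure.

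For every $n$, the set $S$ is a preimage under $\cT_{0,n}$. Thus $|\int_Sg\,\rmd\mu|\le\|\cP_{0,n}g\|_1\to0$ for each $g$ as in (d). Since $\cV$ is dense in $L^1(m)$, the function $1_S$ is constant almost everywhere.
\end{proof}

\section{Proofs of Theorems \ref{thB} and \ref{thC}}

We begin with two observations, valid for every admissible sequence. Let $f$ be a density and $\nu=f\mu$. Since $\|\cP_{0,s}f\|\le2A\|f\|$, Theorem~\ref{thA}(a) gives
\begin{equation}\label{tail}
\nu(|Z_{s+n}-Z_s|\ge\rho)\le C\|f\|e^{-c\rho^2/n}.
\end{equation}
Next, fix $n_1$ with $A\gamma^{n_1}\le1/2$, and let $0=t_0<t_1<\cdots$ have gaps at least $n_1$. Define
\[
f_{z_0}=f1_{M_{z_0}},\qquad f_{z_0\dots z_i}=1_{M_{z_i}}\cP_{t_{i-1},t_i}f_{z_0\dots z_{i-1}} .
\]
The integral of $f_{z_0\dots z_i}$ is the probability that $(Z_{t_0},\dots,Z_{t_i})=(z_0,\dots,z_i)$. Its normalization is the conditional density $\hat f_i$ of the orbit at time $t_i$, given this history. By (DFLY) and induction on $i$,
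\begin{equation}\label{hist}
\int\|\hat f_i\|\,\rmd\nu=\sum_{z_0,\dots,z_i}\|f_{z_0\dots z_i}\|\le\|f\|+2A .
\end{equation}

\subsection{Proof of Theorem \ref{thB}}
{\bf Step 1. Solutions with linear growth.}
Fix a coordinate vector $\bp$. Let $v^k$ be the solution that equals $\bp\cdot\pi$ at time $-k$. By Theorem~\ref{thA}(a),
\begin{equation}\label{lin}
\|v^k_t-\bp\cdot y\|_{[y]}\le C\sqrt{1+t+k}.
\end{equation}
So Proposition~\ref{cacc} bounds the average of $G(v^0_t,z)^2$ over $Q_{R/2}(2R^2,0)$ by $C$, for large integers $R$. By stationarity, the average of $\E\,G(v^k_0,0)^2$ over
\[
I_R=\{k:|k-2R^2|\le R^2/4\}
\]
is at most $C$. Let $w^R$ be the average of $v^k$ over $k\in I_R$, minus the constant that makes $\bar w^R_0(0)=0$.

Translating $\omega$ by a fixed $(t,z)$ shifts $I_R$ by $t$. By \eqref{lin}, the $O(|t|)$ terms affected contribute $O(|t|/R)$ to any local increment of $w^R$. Hence the restrictions of $w^R_t-\bar w^R_t(z)$ to $B_1(z)$ form a stationary field in $(t,z)$, up to errors that tend to zero. Their norms are bounded in $L^2(\P)$. By \eqref{mass}, $w^R_t$ is therefore bounded in $L^2(\Omega\times M_z)$ for each $(t,z)$.

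Let $w=w^\bp$ be a weak limit point. Almost surely, $w_t=P_tw_{t-1}$ for all $t\in\Z$, and the local increments of $w$ are stationary. The unit ball of $\cV$ is closed in $L^1$, so Mazur's and Fatou's lemmas give $\E\,G(w_0,0)^2\le C$. In particular, $w$ is a solution, and $\nabla\bar w$ and the current $j^w$ are stationary and square integrable. Also $\E\nabla\bar w=\bp$, since $\bar v^k_t(z)-\bp\cdot z$ is bounded and stationary in $z$. Extend $w^\bp$ linearly to all $\bp\in\R^d$, and define a matrix $\bar\ba$ by $\bar\ba\bp=-\E j^{w}$.

We use the ergodic theorem for increasing families of boxes \cite[Chapter 6]{Kr85}. For almost every $\omega$, as $R\to\infty$, the rescalings of $G(w_t,z)$ are bounded in $L^2_{\rm loc}$. Those of $\nabla\bar w$ and $j^w$ converge weakly to $\bp$ and $-\bar\ba\bp$. Let $k_R$ be the mean of $\bar w$ over $Q_R(0,0)$. The Poincar\'e inequality in space and \eqref{mass} in time show that the rescalings of $(\bar w-k_R)/R$ are bounded in $L^2_{\rm loc}$. So Proposition~\ref{blow} applies to $(w-k_R)/R$. It gives $\bar\ba\bp\cdot\bp\ge c|\bp|^2$. Put $\Gamma=\bar\ba+\bar\ba^T$, and fix such an $\omega$.

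\medskip
{\bf Step 2. Identification of the limit.}
Let $u^k$ be as in Lemma~\ref{unif}, where $f_k$ is supported in one cell $M_{z_k}$ and $z_k/R_k\to x_0$. Let $(U,\bj)$ be a subsequential limit. Apply Proposition~\ref{blow} to $u^k-(w^\bp-k_{R_k})/R_k$. By \eqref{const},
\[
|\bj+\bar\ba\bp|\le C|\nabla U-\bp|\qquad\text{a.e.},
\]
simultaneously for all rational $\bp$. Letting $\bp$ approach the value of $\nabla U$ at a given point, we obtain $\bj=-\bar\ba\nabla U$. Thus $U$ solves a heat equation with constant coefficients. It has unit mass and satisfies a Gaussian bound centered at $(\tau_0,x_0)$. Hence
\[
U(\tau,x)=\mathfrak g_{(\tau-\tau_0)\Gamma}(x-x_0).
\]
The sequence was arbitrary. Therefore, for each $a$,
\begin{equation}\label{llt}
n^{d/2}\sup_y\|\cP_{s,s+n}f-\mathfrak g_{n\Gamma}(y-z)\|_{[y]}\to0,
\end{equation}
uniformly over $0\le s\le an$, $|z|\le a\sqrt n$ and densities $f$ supported in $M_z$ with $\|f\|\le a$. By linearity, this proves the local limit theorem.

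\medskip
{\bf Step 3. Convergence of the process.}
Take finitely many times $t_i=\lfloor n\tau_i\rfloor$. By \eqref{tail} and \eqref{hist}, with probability close to $1$ for large $a$, we have $|Z_{t_i}|\le a\sqrt n$ and $\|\hat f_i\|\le a$ for all $i$. Then \eqref{llt} identifies the conditional law of the next increment. So the finite-dimensional distributions of $W_n$ converge to those of $\Gamma^{1/2}\mathbf B$. By \eqref{tail} and Kolmogorov's criterion, $W_n$ is tight and all moments of $\sup|W_n|$ are bounded. Convergence in $\cW_p$ follows from \cite[Theorem 6.9]{V09}. \qed

\subsection{Proof of Theorem \ref{thC}}
Constants may now depend on $L$. The exponent $\beta\in(0,1)$ will be decreased finitely many times. Define the averaged kernel and a modified norm by
\[
q_{s,n}(y)=\E\,\mu\big(M_0\cap\cT_{s,s+n}^{-1}M_y\big),\qquad[f]_n=\|f\|_1+\gamma^{n^{1/4}}\|f\| .
\]
The kernel $q_{s,n}$ inherits the bounds (a) and (b) of Theorem~\ref{thA}. We will use the following elementary fact. Suppose that two probability vectors on $\Z^d$ differ pointwise by at most $\kappa n^{-d/2-\beta}$, where $\kappa\ge1$, and that one has Gaussian tails on the scale $\sqrt n$. Then their $\ell^1$ distance is at most $C\kappa n^{-\beta/2}$. This follows by truncating at distance $\sqrt n\log n$.

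\medskip
{\bf Step 1. Concentration of the transition probabilities.}

\begin{lem}\label{conc}
For all $s,n,z$ there is an event of probability at least $1-C\exp(-cn^\beta)$ on which every density $f$ supported in $M_z$ satisfies
\[
\sum_y\big|\overline{\cP_{s,s+n}f}(y)-q_{s,n}(y-z)\big|\le C[f]_n\,n^{-\beta}.
\]
\end{lem}

\begin{proof}
We may assume that $n$ is large. Let $r=\lceil n^{1/2-\eps}\rceil$, where $0<\eps\le1/4$, and set
\[
F_y(\omega)=\int\chi_{y,r}\,\cP_{s,s+n}\chi_{z,r}\,\rmd\mu .
\]

1. After $\lceil n^{1/4}\rceil$ steps, the image of $f-\chi_{z,r}$ has integral zero, support in $B_{2r}(z)$ and norm at most $C[f]_n$. Divide the remaining time into three nearly equal parts. Apply Theorem~\ref{thA}(d), (DFLY) and Theorem~\ref{thA}(a) on these parts, in that order. Also apply Theorem~\ref{thA}(b) to $\chi_{z,r}$. We obtain, for every $\omega$ and $y$,
\begin{equation}\label{smooth}
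\|\cP_{s,s+n}f-F_y\|_{[y]}\le C[f]_n\,n^{-d/2-\eps\alpha}.
\end{equation}
Taking $f=1_{M_z}$ and averaging gives $|\E F_y-q_{s,n}(y-z)|\le Cn^{-d/2-\eps\alpha}$.

2. Let $\omega^x$ be obtained from $\omega$ by replacing $\omega_x$ with an arbitrary value. Let $u$ and $u^x$ be the solutions starting from $\chi_{z,r}$ at time $s$, in the media $\omega$ and $\omega^x$. Then
\[
u^x_t-u_t=P^\omega_t(u^x_{t-1}-u_{t-1})+g_{t,x},\qquad g_{t,x}=(P_t^{\omega^x}-P_t^\omega)u^x_{t-1}.
\]
The two operators agree on constants and on functions supported outside $B_L(x)$. So in $g_{t,x}$ we may replace $u^x_{t-1}$ by $(u^x_{t-1}-\bar u^x_{t-1}(x))1_{B_L(x)}$. It follows that $g_{t,x}$ has integral zero and support in $B_{L+1}(x)$, and that
\[
\|g_{t,x}\|\le C\sum_{x'\in B_L(x)}G(u^x_{t-1},x').
\]
Proposition~\ref{hole}, in the medium $\omega^x$, gives $\sum_t\|g_{t,x}\|^2\le Cr^{-d-\theta}$.

Take finitely many numbers $\lambda_x$ with $\sum\lambda_x^2\le1$. Apply Proposition~\ref{source}, in the medium $\omega$, to $\sum_x\lambda_x(u^x-u)$ up to time $s+n$. Since $\|\chi_{y,r}\|_2\le r^{-d/2}$,
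\[
\Big|\sum_x\lambda_x\big(F_y(\omega^x)-F_y(\omega)\big)\Big|\le Cr^{-d-\theta/2}.
\]
By duality, $\sum_x(F_y(\omega^x)-F_y(\omega))^2\le Cr^{-2d-\theta}$. Theorem~\ref{blm} now yields
\[
\P\big(|F_y-\E F_y|>r^{-d-\theta/4}\big)\le2\exp(-cr^{\theta/2}).
\]
Choose $\eps$ so small that $r^{-d-\theta/4}\le n^{-d/2-\theta/16}$. Take a union bound over $y\in B_n(z)$ and combine it with \eqref{smooth}. This gives a pointwise bound, which implies the $\ell^1$ bound.
\end{proof}

{\bf Step 2. The averaged kernel is almost Gaussian.}
Let $V_{s,n}$ be the covariance matrix of $q_{s,n}$. By Theorem~\ref{thA}(a) and (c), there is $n_0\ge n_1$ such that $cnI\le V_{s,n}\le CnI$ for $n\ge n_0$. Let $\tilde q_{s,n}$ be the law of the coordinatewise integer part of a centered Gaussian vector with covariance $V_{s,n}$.

\begin{lem}\label{gauss}
For $n\ge n_0$ we have $\sum_y|q_{s,n}(y)-\tilde q_{s,n}(y)|\le Cn^{-\beta}$. If the time shift $\sigma$ of Theorem~\ref{thC} exists, then $|V_{s,n}/n-\Gamma|\le Cn^{-\beta}$ for some matrix $\Gamma$.
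\end{lem}

\begin{proof}
1. We show that $q_{s,n}$ has mean zero. Translation invariance and the identity $\sum_y\cP_{s,t-1}1_{M_y}=1$ show that the averaged mean of the step at time $t$ is $\E\sum_yy\,\mu(E_t(0,y))$. Average this over the translates in a box $B=B_R(0)$. By (FLUX), up to an error $O(1/R)$, the result is the expectation of
\[
\frac1{2|B|}\sum_{z,y,x\in B}(y-z)\,h_t(z,y,x).
\]
This sum vanishes because $h_t$ is alternating. Let $R\to\infty$.

2. Divide $[s,s+n]$ into $k$ intervals with lengths in $[\ell,2\ell]$, where $\ell\ge\max(\sqrt n,n_0)$. Let $q_i$ and $V_i$ be their kernels and covariances. Outside an event of probability $Cn^{d+1}\exp(-c\ell^\beta)$, Lemma~\ref{conc} holds for all these intervals and all $|z|\le n$. Apply it to the conditional densities $\hat f_i$ arising from $1_{M_0}$ at time $s$. Using \eqref{hist} and averaging over $\omega$, we get
\begin{equation}\label{conv}
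\|q_{s,n}-q_1*\cdots*q_k\|_{\ell^1}\le Ck\ell^{-\beta},\qquad\Big|V_{s,n}-\sum_iV_i\Big|\le Cn(k\ell^{-\beta})^{1/2}.
\end{equation}
The second bound follows from the first, since both laws are centered and have fourth moments $O(n^2)$.

Take $k=\lceil n^{\beta/4}\rceil$. By \eqref{conv} and Theorem~\ref{bent}, the masses that $q_{s,n}$ and $\tilde q_{s,n}$ give to any box differ by $O(n^{-\beta/8})$. Average over $B_r(y)$ with $r=n^{1/2-\beta/(16d)}$, and use Theorem~\ref{thA}(b). This gives
\[
|q_{s,n}(y)-\tilde q_{s,n}(y)|\le Cr^{-d}n^{-\beta/8}+Cn^{-d/2}(r/\sqrt n)^\alpha .
\]
The first assertion follows, with a smaller exponent.

3. If $\sigma$ exists, then $V_{s,n}=V_{0,n}$. Let $\eps=\beta/6$ and $\ell^{1+\eps}\le n\le\ell^{1+4\eps}$. Use \eqref{conv} with all intervals but one of length $\ell$. It gives
\[
|V_{0,n}/n-V_{0,\ell}/\ell|\le C\ell^{-\eps}.
\]
So $V_{0,\ell}/\ell$ converges at a polynomial rate along the sequence $\ell_{i+1}=\lceil\ell_i^{1+\eps}\rceil$. For large $i$, every $n\in[\ell_{i+1},\ell_{i+2}]$ lies in the range above with $\ell=\ell_i$. This proves the second assertion.
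\end{proof}

{\bf Step 3. The coupling.}
Let $t_i=n_0i^b$ and $\ell_i=t_{i+1}-t_i$, where the integer $b\ge3$ is so large that $\sum_i\ell_i^{-\beta}<\infty$. Put
\[
\Gamma_k=V_{t_i,\ell_i}/\ell_i\qquad\text{for }t_i<k\le t_{i+1}.
\]
Let $\mathcal K(\omega)\ge1$ be the least integer such that the event of Lemma~\ref{conc} holds for $(t_i,\ell_i,z)$ whenever $i\ge\mathcal K$ and $|z|\le t_i$. It has a stretched exponential tail.

Fix $\omega$ and $f$. Given $Z_{t_0},\dots,Z_{t_i}$, couple $Z_{t_{i+1}}-Z_{t_i}$ maximally with the integer part of a centered Gaussian vector $\xi_i$ of covariance $V_{t_i,\ell_i}$. Use a fresh independent uniform variable for each $i$. The conditional law of $\xi_i$, given this history and the earlier uniform variables, is always the same. So the $\xi_i$ are independent. With further independent randomness, write $\xi_i=\sum_{t_i<k\le t_{i+1}}Y_k$, where the $Y_k$ have the required joint law.

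For $i\ge\mathcal K$, Lemmas~\ref{conc} and~\ref{gauss} bound the conditional probability that the coupling fails by $C[\hat f_i]_{\ell_i}\ell_i^{-\beta}$. By \eqref{hist},
\[
\nu\big([\hat f_i]_{\ell_i}>2\big)\le C\|f\|\gamma^{\ell_i^{1/4}} .
\]
The $p$-th roots of these probabilities are summable for every $p$. Off these events, the conditional failure probabilities are bounded by the summable sequence $C\ell_i^{-\beta}$, so the number of remaining failures has a bounded exponential moment. Hence the number $\mathcal M$ of failures with $i\ge\mathcal K$ satisfies $\|\mathcal M\|_p\le C_{p,f}$.

There are $O(n^{1/b})$ blocks that meet $[0,n]$, each of length $O(n^{1-1/b})$. Let $S$ be the largest oscillation of $Z_k$ or of $\sum_{l\le k}Y_l$ within one of them. By \eqref{tail} and a union bound,
\[
\|S\|_{2p}\le C_{p,f}\big(n^{1-1/b}\log(n+1)\big)^{1/2}.
\]
Each successful block contributes a rounding error of at most $1$. Therefore
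\[
\max_{k\le n}\Big|Z_k-\sum_{l\le k}Y_l\Big|\le Cn^{1/b}+2(\mathcal K+\mathcal M+1)S .
\]
This proves \eqref{asip} with $\delta=1/(3b)$. The almost sure bound follows from the Borel--Cantelli lemma along powers of $2$. The Wasserstein bound follows because $\mathbf B_n$ differs from its piecewise linear interpolation by $O(\sqrt{\log(n+1)/n})$ in $L^p$.

Finally, suppose that $\sigma$ exists. By Lemma~\ref{gauss}, $|\Gamma_k-\Gamma|\le Ck^{-c}$. Replace $Y_k$ by $\Gamma^{1/2}\Gamma_k^{-1/2}Y_k$. By Doob's inequality, this preserves \eqref{asip}, possibly with a smaller $\delta$. \qed

\section{Applications of the main results}

We verify admissibility for two classes of maps. In each class, all data may vary arbitrarily with space and time, subject to the stated bounds.

\subsection{Deterministic walks with gates}
Let $M=\R/\Z$ with Lebesgue measure, and let $\|v\|_\cV=\|v\|_1+\var v$. Fix $\varrho>0$ and $A_0\ge\Lambda\ge1/\varrho$. At time $n$, partition each cell into arcs of length at least $\varrho$, called gates. Let $\Pi_n$ be a $\mu$-preserving map that sends each gate of $M_z$ isometrically into a cell $M_y$ with $|y-z|\le1$. We assume that:
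\begin{itemize}
\item[(i)] some gate of $M_z$ stays in $M_z$, and some gate goes to each of the $2d$ nearest neighbors;
\item[(ii)] the total length sent from $M_z$ to $M_y$ equals that sent from $M_y$ to $M_z$.
\end{itemize}
Let $S_n$ act on $M_z$ by a Lebesgue-preserving $C^2$ circle map $S_{n,z}$ with $\Lambda\le|S_{n,z}'|\le A_0$ and $|S_{n,z}''|\le A_0$. Put $T_n=S_n\circ\Pi_n$. No Markov property is required. With fixed gates and no dependence on $n$, this is a deterministic walk of the form considered in \cite{AL20}, with a common invariant measure and symmetric gates.

\begin{thm}
The sequence $\{T_n\}$ is admissible, with constants depending only on $d,\varrho,\Lambda,A_0$. Hence Theorem~\ref{thA} and Corollary~\ref{polya} apply. Theorem~\ref{thB} applies if the gates and circle maps are stationary and ergodic. Theorem~\ref{thC} applies if, for instance, the gates are the same in all cells and the sequences $(S_{n,z})_{n\ge1}$ are i.i.d.\ in $z$.
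\end{thm}

\begin{proof}
Property (INV) is clear, and (ii) gives (FLUX) with $h_n=0$. By (i), $\Lambda\ge2d+1>2$. For a gate $I$ and a map $S=S_{n,z}$, we have
\[
\var(v1_I)\le2\var_Iv+\frac2\varrho\int_I|v|\,\rmd m,\qquad\var(P_Sv)\le\frac1\Lambda\var v+A_0\|v\|_1 .
\]
These give (DFLY) with $\gamma=2/\Lambda$.

Let $f$ be a density in one cell with $\|f\|\le a$. Divide the circle into $\lceil2a\rceil$ equal arcs. On one of them, say $I$, we have $f\ge1/2$. Then $\cP_{s,s+n}f\ge A_0^{-n}/2$ almost everywhere on $\cT_{s,s+n}I$.

If an arc contains a gate, its image covers a cell. Otherwise the gates cut it into at most two pieces, and its image either covers a cell or contains an arc that is longer by a factor $\Lambda/2$. So the image of $I$ covers a cell within a time bounded in terms of $a$. By (i), the image of a cell covers that cell and its nearest neighbors. Thus two densities as in (MIX) are both bounded below on a common cell after a bounded time.
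\end{proof}

\subsection{Stirring by incompressible flows}
Let $d\ge2$, and identify $X$ with $\R^d$, divided into unit cubes. Let $\Phi_n$ be the time-one map of
\[
\dot x_i=\sum_j\partial_j\Psi^n_{ij}(t,x),
\]
where $\Psi^n$ is antisymmetric with $C^2$ norm at most $A_0$. Assume that the speed is less than $1$. Assume also that $\mu(M_z\cap\Phi_n^{-1}M_y)\ge\varrho>0$ when $y$ is $z$ or one of its nearest neighbors. For an integer $\Lambda$, let $S(z+x)=z+(\Lambda x\bmod1)$ for $x\in[0,1)^d$, and put $T_n=S\circ\Phi_n$.

Regard $M$ as a torus. We use a quasi-H\"older norm as in \cite{Sa00}:
\[
\|v\|_\cV=\|v\|_1+|v|_\cV,\qquad|v|_\cV=\sup_{0<\eps\le1}\frac1\eps\int_M\osc\big(v,\{x':|x'-x|<\eps\}\big)\,\rmd x ,
\]
where $\osc$ is the essential oscillation.

\begin{thm}
If $\Lambda$ is large enough in terms of $d,A_0,\varrho$, then $\{T_n\}$ is admissible. Theorem~\ref{thB} applies if the fields $\Psi^n$ are stationary and ergodic. Theorem~\ref{thC} applies if they are translation-equivariant local functions of variables that are i.i.d.\ in space.
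\end{thm}

\begin{proof}
Property (INV) is clear. The maps $\Phi_n$ are uniformly bi-Lipschitz, and the $\eps$-neighborhood of the boundary of a cube has volume $O(\eps)$. Hence $\|f\circ\Phi_n^{-1}\|\le C_0\|f\|$, with $C_0$ independent of $\Lambda$. Also $|P_Sv|_\cV\le|v|_\cV/\Lambda$. With $\gamma=C_0/\Lambda$, it follows that
\[
\sum_z|(P_nf)(z,\cdot)|_\cV\le\gamma\|f\| .
\]
Take $\gamma\le\min(1/6,\varrho/2)$. Then (DFLY) holds.

After a time depending only on $a$, a density with $\|f\|\le a$ has norm at most $3$. One step later, the sum of its oscillations over the cells is at most $1/2$. So it is bounded below on some nearby cell, by a constant depending only on $a$. Moreover, $P_n1_{M_z}\ge\varrho-\gamma$ on $M_z$ and its nearest neighbors. This gives (MIX).

For (FLUX), let $z_0,\dots,z_k$ be the cubes visited successively by a trajectory of the flow during one unit of time. They are within distance $1$ of each other. By the area formula, almost every trajectory crosses faces only finitely often, and the integral of $k$ over each starting cube is bounded. The oriented edge from $z_0$ to $z_k$ differs from the sum of the edges from $z_i$ to $z_{i+1}$ by the boundaries of the triangles $(z_0,z_i,z_{i+1})$. Integrate over starting points. Up to bounded circulations around triangles, $b_n$ is then the flux of the vector field through the faces, integrated in time.

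By Stokes' theorem, the flux through a face is a signed sum of integrals of $\Psi^n$ over its boundary faces of dimension $d-2$. Each of these contributes a bounded circulation around a unit square of $\Z^d$, and a square is a sum of two triangles. This gives (FLUX), by a construction that commutes with translations.
\end{proof}

\appendix
\section{}

\begin{thm}[\cite{Na58,Mo64}; see \cite{AS67} for non-symmetric coefficients]\label{dgnm}
Let $\ba$ be a measurable matrix field on an open box $\mathcal O$, with $\ba\xi\cdot\xi\ge c_0|\xi|^2$ and $|\ba|\le1/c_0$. Let $U$ be a weak solution of $\partial_\tau U=\dv(\ba\nabla U)$ with $U,\nabla U\in L^2_{\rm loc}$. Then $U$ is continuous. Moreover, there are $\alpha_0\in(0,1)$ and $C$, depending only on $d$ and $c_0$, such that the following hold.
\begin{enumerate}
\item If $\mathcal O=(-\frac14,\frac14)\times(-\frac12,\frac12)^d$ and $\vartheta\le1/4$, the oscillation of $U$ on $(-\vartheta^2,\vartheta^2)\times(-\vartheta,\vartheta)^d$ is at most $C\vartheta^{\alpha_0}\|U\|_{L^2(\mathcal O)}$.
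\item If $\mathcal O=(\tau_0,\infty)\times\R^d$, $U\ge0$ and $U(\tau,x)=0$ at some point, then $U$ vanishes at all earlier times.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{BLM03}]\label{blm}
Let $F$ be a function of finitely many independent random variables. Let $F^{(i)}$ be its value when the $i$-th variable is replaced by an independent copy. If $\sum_i(F-F^{(i)})^2\le v$ almost surely, then $\P(|F-\E F|>t)\le2e^{-t^2/(4v)}$ for $t>0$.
\end{thm}

\begin{thm}[\cite{Be05}]\label{bent}
Let $\xi_1,\dots,\xi_k$ be independent centered random vectors in $\R^d$ whose sum has an invertible covariance matrix $V$. For every convex Borel set $E$,
\[
\Big|\P\Big(\sum_i\xi_i\in E\Big)-\int_E\mathfrak g_V\Big|\le C_d\sum_i\E|V^{-1/2}\xi_i|^3 .
\]
\end{thm}

\begin{thebibliography}{99}
\bibitem{AL20} R. Aimino and C. Liverani, Deterministic walks in random environment, Ann. Probab. 48 (2020), 2212--2257.
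\bibitem{ABM18} S. Armstrong, A. Bordas and J.-C. Mourrat, Quantitative stochastic homogenization and regularity theory of parabolic equations, Anal. PDE 11 (2018), 1945--2014.
\bibitem{Ar67} D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, Bull. Amer. Math. Soc. 73 (1967), 890--896.
\bibitem{AS67} D. G. Aronson and J. Serrin, Local behavior of solutions of quasilinear parabolic equations, Arch. Rational Mech. Anal. 25 (1967), 81--122.
\bibitem{AvL87} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987), 803--847.
\bibitem{Be05} V. Bentkus, A Lyapunov-type bound in $\R^d$, Theory Probab. Appl. 49 (2005), 311--323.
\bibitem{BB84} D. Berend and V. Bergelson, Ergodic and mixing sequences of transformations, Ergodic Theory Dynam. Systems 4 (1984), 353--366.
\bibitem{BLM03} S. Boucheron, G. Lugosi and P. Massart, Concentration inequalities using the entropy method, Ann. Probab. 31 (2003), 1583--1614.
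\bibitem{CR07} J.-P. Conze and A. Raugi, Limit theorems for sequential expanding dynamical systems on $[0,1]$, Contemp. Math. 430 (2007), 89--121.
\bibitem{Da87} E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, Amer. J. Math. 109 (1987), 319--333.
\bibitem{De99} T. Delmotte, Parabolic Harnack inequality and estimates of Markov chains on graphs, Rev. Mat. Iberoamericana 15 (1999), 181--232.
\bibitem{DL25} M. F. Demers and C. Liverani, Central limit theorem for sequential dynamical systems, arXiv:2502.07765.
\bibitem{DK08} J.-D. Deuschel and H. K\"osters, The quenched invariance principle for random walks in random environments admitting a bounded cycle representation, Ann. Inst. Henri Poincar\'e Probab. Stat. 44 (2008), 574--591.
\bibitem{DH25} D. Dolgopyat and Y. Hafouta, Berry--Esseen theorems for sequences of expanding maps, Probab. Theory Related Fields (2025).
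\bibitem{DK23} D. Dolgopyat and D. Karagulyan, Dynamical random walk on the integers with a drift, arXiv:2008.03816.
\bibitem{DSV09} D. Dolgopyat, D. Sz\'asz and T. Varj\'u, Limit theorems for locally perturbed planar Lorentz processes, Duke Math. J. 148 (2009), 459--499.
\bibitem{FS86} E. B. Fabes and D. W. Stroock, A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash, Arch. Rational Mech. Anal. 96 (1986), 327--338.
\bibitem{FW26} N. Fleming-V\'azquez and Z. Wang, Rates in the weak invariance principle for slowly mixing sequential dynamical systems, arXiv:2611.12263.
\bibitem{HNTV17} N. Haydn, M. Nicol, A. T\"or\"ok and S. Vaienti, Almost sure invariance principle for sequential and non-stationary dynamical systems, Trans. Amer. Math. Soc. 369 (2017), 5293--5316.
\bibitem{KT17} G. Kozma and B. T\'oth, Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices, Ann. Probab. 45 (2017), 4307--4347.
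\bibitem{Kr85} U. Krengel, Ergodic Theorems, de Gruyter, Berlin, 1985.
\bibitem{Le06} M. Lenci, Typicality of recurrence for Lorentz gases, Ergodic Theory Dynam. Systems 26 (2006), 799--820.
\bibitem{Lep25} J. Lepp\"anen, A local limit theorem for a random walk in an intermittent dynamical environment, arXiv:2509.15158.
\bibitem{LW24} Z. Liu and Z. Wang, Wasserstein convergence rates in the invariance principle for sequential dynamical systems, Nonlinearity 37 (2024).
\bibitem{Mo64} J. Moser, A Harnack inequality for parabolic differential equations, Comm. Pure Appl. Math. 17 (1964), 101--134.
\bibitem{MT97} F. Murat and L. Tartar, $H$-convergence, in: Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, Boston, 1997, 21--43.
\bibitem{Na58} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958), 931--954.
\bibitem{Os87} H. Osada, Diffusion processes with generators of generalized divergence form, J. Math. Kyoto Univ. 27 (1987), 597--619.
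\bibitem{Sa00} B. Saussol, Absolutely continuous invariant measures for multidimensional expanding maps, Israel J. Math. 116 (2000), 223--248.
\bibitem{Si82} Ya. G. Sinai, The limiting behavior of a one-dimensional random walk in a random medium, Theory Probab. Appl. 27 (1982), 256--268.
\bibitem{To86} B. T\'oth, Persistent random walks in random environment, Probab. Theory Related Fields 71 (1986), 615--625.
\bibitem{V09} C. Villani, Optimal Transport: Old and New, Springer, Berlin, 2009.
\bibitem{Wi71} K.-O. Widman, H\"older continuity of solutions of elliptic systems, Manuscripta Math. 5 (1971), 299--308.
\bibitem{Yu86} V. V. Yurinskii, Averaging of symmetric diffusion in a random medium, Siberian Math. J. 27 (1986), 603--613.
\end{thebibliography}

\end{document}
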